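\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Omt}{\tilde{\Omega}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cY}{\mathcal{Y}}

\title{Directed Hopsets and Parallel Shortest Paths\\ Below the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Single-source shortest paths in a directed graph with $n$ vertices, $m$ edges and polynomially bounded nonnegative integer weights can be computed with nearly linear work and span $n^{1/2+o(1)}$. A polynomially smaller span with almost linear work has been known only for graphs of polynomially large average degree, even for reachability. This paper gives an algorithm for \emph{all} directed graphs with work $m^{1+o(1)}$ and span $O(n^{1/2-\delta})$, where $\delta>0$ is a very small absolute constant. On dense graphs the span drops to $n^{0.136}$, from the previous $n^{1/4+o(1)}$.

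The algorithm constructs, for any constant $\epsilon>0$, a $(\beta,\epsilon)$-hopset with $O(n)$ edges and $\beta=O(n^{1/2-\delta})$. No almost linear time construction with such a hopbound was known, even sequentially. The analysis shows that wherever the usual recursive partition performs at its worst, the paths that are hard to shortcut run in few directions, so the partition can be aligned with them. This rests on a power saving in the tripod packing problem, which we also prove.
\end{abstract}

\section{Introduction}

A parallel algorithm is measured by its \defn{work}, the number of operations it performs, and its \defn{span}, the length of its longest chain of dependent operations. For shortest paths in directed graphs it has proved difficult to keep both small. Fineman~\cite{Fin18} obtained $\Ot(m)$ work and $\Ot(n^{2/3})$ span for reachability, and Jambulapati, Liu and Sidford (JLS)~\cite{JLS19} lowered the span to $n^{1/2+o(1)}$. Cao, Fineman and Russell (CFR)~\cite{CFR20} reached the same bounds for $(1+\epsilon)$-approximate shortest paths, and their result was later extended to exact distances~\cite{RHMGZ23,CF23}.

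There are two known ways to go below $\sqrt n$. One can divide the span by a factor $r$ at the price of $\Ot(mr^2+nr^4)$ work~\cite{CFR20b}. Or one can assume that the graph is not sparse. With $\Ot(m)$ work, Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak~\cite{ABPS26} obtain span $(n^{3+o(1)}/m)^{1/4}$ for shortest paths and $(n^{\omega+o(1)}/m)^{1/(2\omega-2)}$ for reachability, where $\omega$ is the exponent of matrix multiplication. When $m=n^{1+o(1)}$, neither approach improves the exponent $1/2$ with almost linear work. This paper shows that the exponent can be improved at every density.

\subsubsection*{Hopsets}

A \defn{$(\beta,\epsilon)$-hopset} is a set of weighted edges whose addition shortens no distance and provides, for each pair of vertices, a $(1+\epsilon)$-approximate shortest path with at most $\beta$ edges. Given one, a hop-limited search~\cite{KS97} approximates the distances from a source with span about $\beta$.

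Random sampling~\cite{UY91} gives linear-size hopsets with $\beta=\Ot(\sqrt n)$, and for $\epsilon=0$ this is essentially optimal~\cite{BH23}. For constant $\epsilon>0$, Bernstein and Wein~\cite{BW23}, building on Kogan and Parter~\cite{KP22}, showed that $\beta=\Ot(n^{1/3})$ is possible with $\Ot(n)$ edges. The fastest construction of those hopsets takes $mn^{2/3+o(1)}$ time~\cite{BDHNR26}. In almost linear time on sparse graphs, the exponent $1/2$ of CFR has remained the best, even if only reachability has to be preserved.

\subsubsection*{Our results}

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ with the following property. Let $G$ be a directed graph with weights in $\{0\}\cup[1,W]$, where $W=n^{O(1)}$, and let $0<\epsilon<1$ and $1\le t\le n$. A randomized parallel algorithm constructs, with high probability, a $(\beta,\epsilon)$-hopset with $O(nt)$ edges and
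\[
\beta=(n/t)^{1/2-\delta}\,n^{o(1)}\epsilon^{-O(1)}.
\]
Its work is $(m+nt^{\omega-1})\,n^{o(1)}\epsilon^{-O(1)}$, and its span is $(n/t)^{1/2-\delta}n^{o(1)}\epsilon^{-O(1)}$.
\end{theorem}

The main case is $t=1$, which needs no matrix multiplication. After decreasing $\delta$ slightly to absorb the $n^{o(1)}$, it gives a linear-size hopset with hopbound $O(n^{1/2-\delta})$ in $m^{1+o(1)}$ work for every constant $\epsilon$. Taking $t=(m/n)^{1/(\omega-1)}$ instead gives exact shortest paths with work $m^{1+o(1)}$ and span
\[
(n^{\omega}/m)^{(1/2-\delta)/(\omega-1)}\,n^{o(1)}
\]
(Theorem~\ref{thm:sssp}). For $\omega>2$ this is polynomially below both span bounds of~\cite{ABPS26} for every $n\le m\le n^2$.

The result falls short of the ideal in two ways. The constant $\delta$ comes from the triangle removal lemma and is tiny, so we are far from the hopbound $n^{1/3}$ that is known to exist. Also, each factor $n^{o(1)}$ above is $2^{O(\sqrt{\log n}\log\log n)}$, whereas the work overhead in~\cite{CFR20,ABPS26} is polylogarithmic. We leave both gaps open.

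The saving comes from a statement in extremal combinatorics. A set of integer triples is a \defn{tripod packing}, or is \emph{2-comparable}, if whenever two distinct triples agree in one coordinate, one of them is strictly smaller in both other coordinates.

\begin{theorem}\label{thm:tripod}
There is a constant $c_0\in(0,1)$ such that every tripod packing in $[L]^3$ has $O(L^{2-c_0})$ elements.
\end{theorem}

The bound $o(L^2)$ is due to Tiskin~\cite{Tis07} and Loh~\cite{Loh15}. Gowers and Long~\cite{GL21} constructed packings of size $L^{1.546}$. They also proved a power saving under an additional acyclicity hypothesis, and left the general case open. Our proof follows their induction and adds one idea that removes the hypothesis.

\subsection{Overview of the algorithm and analysis}

\subsubsection*{Previous algorithms}

The algorithms of Fineman, JLS and CFR search forwards and backwards from random pivots, put vertices reached by the same searches into a common cell, and recurse on the cells. A \defn{bridge} of a path is a vertex that both reaches the path and is reached from it. A path with many bridges is shortcut through a sampled one. Otherwise, $\ell$ pivots cut the path into about $\ell$ pieces, and each piece is related to about an $\ell^{-2}$ fraction of the graph inside its cell. If $a$ is the number of pieces and $b$ is this fraction, the product $a^2b$ stays near $1$. The recursion ends at $b=1/n$, which leaves $\sqrt n$ pieces.

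\subsubsection*{Key challenge}

We need a step that makes $a^2b$ polynomially small. Random pivots do not provide one. In a square grid with edges pointing up and right, they cut a horizontal path $\ell$ times and leave cells of area $\ell^{-2}$. Long horizontal cells would be much better for this path, and vertical cells for a vertical path. With two directions a coin flip suffices. But the algorithm does not know the path, and in a general graph paths without bridges might pass through a cell in very many directions.

\subsubsection*{Our algorithm}

Each step first forms clusters using random pivots. If they already give a small $a^2b$, we are done. Otherwise, only about $\ell^2$ clusters matter. We divide these into much finer cells and let each fine cell join a group whose center lies a short distance behind it along a likely direction. The likely directions are found by a linear program of size $\ell^{O(1)}=n^{o(1)}$. A path that runs in the chosen direction visits few groups, and a last round of pivots inside the groups turns this into a small $a^2b$.

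We keep several devices from CFR: random search radii, separate vertices that add the hopset edges, and sampling those vertices several levels early to control the error. Ending the recursion early with matrix multiplication is from~\cite{ABPS26}. It works for weighted graphs here because our subproblems are disjoint and have few vertices in total.

\subsubsection*{Key ideas of the analysis}

The following idealized picture explains why there are few directions. Take $M$ points and a family of paths with $L$ points each, where every path is the only route between its ends and three paths pass through every point. Choose three reference paths at random. Consider the points whose first, second and third paths have earlier crossed the respective reference paths, and record the three crossing positions. Moving along one path fixes one coordinate and increases the other two, since otherwise there would be a second route. So the triples form a tripod packing in $[L]^3$. Its expected size is about $L^6/M^2$, and Theorem~\ref{thm:tripod} forces $M\ge L^{2+\Omega(1)}$. With only about $L^2$ points, three different directions therefore cannot be typical. Lemma~\ref{lem:chains} is the rigorous version. The dichotomy is inspired by the ``broad or narrow'' arguments of harmonic analysis~\cite{BG11}, though we use no result from there.

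The second idea is that one run need not shorten the whole path. It suffices to keep a $1/\mathrm{polylog}\,n$ fraction of the path in long pieces at each of $O(\sqrt{\log n})$ levels. A run then removes an $n^{-o(1)}$ fraction of the hops, and $n^{o(1)}$ runs finish the job.

\section{Preliminaries}

We assume that $m\ge n$ and that $n$ is sufficiently large. Logarithms are to base two. The notations $\Ot$ and $\Omt$ hide fixed powers of $\log n$, where $n$ always refers to the input graph. ``With high probability'' means with probability $1-n^{-c}$ for any desired constant $c$. Write $r_+=\max(r,0)$. We often use the fact that a random variable with values in $[0,M]$ and mean at least $\theta M$ is at least $\theta M/2$ with probability at least $\theta/2$.

\paragraph{Paths.} Paths are simple. For a path $Q$, $|Q|$ is its number of \emph{vertices} and $\len(Q)$ is its total length. Subpaths are contiguous.

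\paragraph{Comparing vertices.} Fix a graph with vertex set $V$, a number $N\ge|V|$ and a radius $R$. The \defn{mass} of $U\subseteq V$ is $\mu(U)=|U|/N$. Put $\kappa(u,u')=(1-\dist(u,u')/R)_+$ and
\[
q_U(u,u')=\frac1N\sum_{z\in U}\Big[\big(\kappa(z,u)-\kappa(z,u')\big)_+ +\big(\kappa(u',z)-\kappa(u,z)\big)_+\Big].
\]
Thus $q_U(u,u')$ is small when $u'$ has nearly all the ancestors of $u$ in $U$, and $u$ has nearly all the descendants of $u'$. Put $d_U(u,u')=q_U(u,u')+q_U(u',u)$, and omit the subscript when $U=V$. Both functions satisfy the triangle inequality, and
\begin{equation}\label{eq:forward}
q_U(u,u')\le 2\dist(u,u')/R .
\end{equation}
A vertex $z$ is a \defn{bridge} of $Q$ if $\dist(u,z)<R$ and $\dist(z,u')<R$ for some $u,u'\in Q$.

\paragraph{Approximate distances.} Let $\omega$ be any exponent such that $N\times N$ matrices can be multiplied with $O(N^\omega)$ operations and polylogarithmic span; $\omega=2.372$ is admissible~\cite{ADVXXZ25}. On a graph with $N\le n$ vertices and polynomially bounded integer lengths, Zwick's algorithm~\cite{Zwi02} computes upper bounds within a factor $1+\epsilon$ of all distances, with $\Ot(N^\omega/\epsilon)$ work. It consists of $\Ot(1)$ integer matrix products, so its span is $\Ot(1)$ for $\epsilon\ge n^{-O(1)}$.

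\section{Algorithm}\label{sec:algorithm}

This section describes one run, \textsc{Shortcut}$(G,D)$, on a graph with positive integer lengths. Its purpose is to remove some of the hops of a path with $h$ vertices and length at most $D$, where $D=n^{O(1)}$. Section~\ref{sec:weighted} combines many runs into a hopset.

\paragraph{Parameters.} With $c_0$ from Theorem~\ref{thm:tripod}, set
\[
\xi=c_0/3000,\qquad \delta=\xi/100,\qquad \alpha=1/2-\delta,\qquad \ell=2^{\lceil\sqrt{\log n}\,\rceil},\qquad J=\lceil\sqrt{\log n}\,\rceil+1 .
\]
Every fixed positive power of $\ell$ eventually exceeds every fixed power of $\log n$. Let $\psi=\Omt(1)$ be the quantity in Lemma~\ref{lem:partition}, and let $\phi=(\psi/6)^J=n^{-o(1)}$. Given an accuracy $n^{-O(1)}\le\epsilon_0<1$, set
\[
\Xi=\Big(\frac{12J\ell^{50}}{\phi\epsilon_0}\Big)^{1/\alpha},\quad
\sigma=\lceil\Xi^2\ell^{24}\log^2n\rceil,\quad
\rho=\frac{J\sigma\log^3n}{\phi^2},\quad
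h=\Big\lceil\rho\log^2n\Big(\frac{n\Xi\ell^{36}}{t}\Big)^{\alpha}\Big\rceil .
\]
The numbers $\Xi,\sigma,\rho$ are $n^{o(1)}\epsilon_0^{-O(1)}$. We assume $h\le n$, since otherwise there is no path to shorten. A subproblem with size bound $N$ uses the radius $R_N=(\epsilon_0/3)(N/n)^\alpha D$.

\paragraph{Ports and shortcutters.} A run begins by choosing a uniformly random set of $\lceil n/\rho\rceil$ vertices, called \defn{ports}. The routine \textsc{AddEdges}$(U)$ draws $\sigma$ independent uniform vertices of $U$, called \defn{shortcutters}. For each shortcutter $z$ and port $u\in U$, it adds the edges $(u,z)$ and $(z,u)$ with their distances in $G[U]$ as lengths, omitting those longer than $2D$.

\begin{algorithm}[ht]
\caption{One run.}
\begin{algorithmic}[1]
\Function{Shortcut}{$G=(V,E),D$}
\State choose the ports; \Call{AddEdges}{$V$}; \Call{Recurse}{$V,n$}
\EndFunction
\Function{Recurse}{$U,N$}\Comment{$|U|\le N$}
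\State \Call{AddEdges}{$U$}
\If{$N\le t$}
\State join all ordered pairs of ports in $U$ by their $(1+\epsilon_0)$-approximate distances in $G[U]$
\Else
\State $(v,\mathcal S)\gets$ \Call{Partition}{$G[U],N,R_N$}
\For{each $S\in\mathcal S$} \Call{Recurse}{$S,vN$}\EndFor
\EndIf
\EndFunction
\end{algorithmic}
\end{algorithm}

It remains to describe \textsc{Partition} (Algorithm~\ref{alg:partition}). Within it, $V$ is the vertex set of the subproblem. All distances, as well as $\mu,\kappa,q,d$, refer to that subproblem with its $N$ and $R$. Every family of sets below is disjoint, but need not cover $V$.

\paragraph{Splitting.} \textsc{Split}$(U,k)$ draws $k$ independent uniform \defn{pivots} from $U$, each with an independent uniform radius in $[0,R]$. A pivot $z$ with radius $r$ gives $u\in U$ a forward label if $\dist(z,u)<r$, and a backward label if $\dist(u,z)<r$. These distances are taken in the whole subproblem, not only inside $U$. Vertices with the same labels form a \defn{cell}. The \defn{key} of a cell is its number of forward labels minus its number of backward labels.

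\paragraph{Shrinking.} \textsc{Shrink}$(\cC,v)$ turns cells in which vertices have few ancestors into sets with few vertices. For $u\in C\in\cC$, let $c(u)$ be the number of $z\in C$ with $\dist(z,u)\le R/8$. Estimate all $c(u)$ by searching from $\lceil v^{-2}\log^2n\rceil$ random vertices of $V$. With high probability every estimate has error at most $vN/4$. Keep the vertices with estimate at most $3vN/4$, and let $H$ consist of the edges between kept vertices in the same member of $\cC$.

Now apply exponential shifts, as in Miller, Peng and Xu~\cite{MPX13}. Each kept $z$ draws an independent exponential variable $E_z$ of mean one. Each kept $u$ chooses the $z$ that minimizes
\[
\dist_H(u,z)+\frac{R}{\log^2n}\ln E_z .
\]
Vertices with the same choice form a set. Return the sets of mass at most $v$. In the unlikely event that some $|\ln E_z|$ exceeds $(\log^2 n)/16$, return nothing.

\paragraph{Refining.} \textsc{Refine}$(\cG,b,k)$ discards the members of $\cG$ of mass greater than $b$. It applies \textsc{Split}$(U,k)$ to each remaining $U$ of mass greater than $b/k^2$, and treats each smaller $U$ as one cell with key $0$. It then chooses $v$ uniformly among the numbers $2^ib/k^2$, $i\ge1$, that are at most $(b/k)\log^3n$. It returns $v$ and the result of applying \textsc{Shrink} with bound $v$ to the cells.

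\begin{algorithm}[ht]
\caption{The partition step. Here $\tau=\ell^{-2-\xi}$ and $s=\lceil\ell^{4\xi}\rceil$.}\label{alg:partition}
\begin{algorithmic}[1]
\Function{Partition}{$G=(V,E),N,R$}
\State $(v_1,\cY)\gets$ \Call{Refine}{$\{V\},1,\ell$}\Comment{the \defn{clusters}}
\State intersect the clusters with the cells of \Call{Split}{$V,\ell^4$}\Comment{the \defn{fine cells}}
\State choose one of four options uniformly at random:
\State\quad (a) $\cG\gets\cY$ and $b\gets v_1$
\State\quad (b) $\cG\gets$ \Call{Shrink}{$\cY,2\tau$} and $b\gets2\tau$
\State\quad (c) $\cG\gets$ the fine cells and $b\gets\ell^{-12}$
\State\quad (d) $\cG\gets$ the groups defined below and $b\gets sv_1\log^2n$
\State \Return \Call{Refine}{$\cG,b,\ell^{12}$}
\EndFunction
\end{algorithmic}
\end{algorithm}

In every option $\ell^{-12}\le b\le1$, so the returned value satisfies $\ell^{-36}\le v\le\ell^{-11}$.

\paragraph{Grouping.} A cluster inherits the key of the cell it came from. Let $y(u)$ be the cluster containing $u$, and put
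\[
\nu(u)=\frac1N\sum_{z\in y(u)}\big(\kappa(z,u)-\tfrac12\big)_+ .
\]
Pick a representative from each fine cell of mass greater than $\ell^{-12}$. Let $X$ be the set of representatives $x$ with $\nu(x)\ge\tau/8$, let $\mu_x$ be the mass of the fine cell of $x$, and let $Y=\{y(x):x\in X\}$. Then $|X|\le\ell^{12}$. Each cluster in $Y$ has mass at least $\tau/4$, so $|Y|\le4\ell^{2+\xi}$. Set
\[
\Delta=\ell^{-1}\log^2n,\qquad\Delta'=\ell^{-4}\log^2n,\qquad L=\lceil\ell^{1-\xi}\rceil,\qquad\eta=3L\Delta' .
\]
A \defn{line} is a sequence $x_1,\dots,x_L$ in $X$ whose clusters have strictly increasing keys and in which $q(x_i,x_{i+1})\le3\Delta'$ for all $i<L$. For $x,x'\in X$, the clusters approximately between them are
\[
Z(x,x')=\{y(x''):\ x''\in X,\ q(x,x'')\le9\Delta,\ q(x'',x')\le\eta\}.
\]
Solve the following linear program in the variables $f_x(y)$, for $x\in X$ and $y\in Y$, where $f_x(Z)=\sum_{y\in Z}f_x(y)$. Maximize $\lambda\le L$ subject to
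\begin{gather}
0\le f_x(y)\le1/s,\qquad f_x(Y)\le1,\qquad\sum_{x\in X}\mu_xf_x(y)\le v_1\log^2n,\label{eq:capacity}\\
\sum_{i=1}^Lf_{x_i}\big(Z(x_1,x_i)\big)\ge\lambda\quad\text{for every line }x_1,\dots,x_L.\label{eq:lines}
\end{gather}
Make each $y\in Y$ a \defn{center} independently with probability $1/s$. Each $x\in X$ applies to each center $y$ independently with probability $sf_x(y)/2$. If $x$ applies to exactly one center, its whole fine cell joins the \defn{group} of that center.

\section{Analysis}\label{sec:analysis}

This section establishes the following guarantee for one run.

\begin{theorem}\label{thm:run}
\textsc{Shortcut}$(G,D)$ takes $(m+nt^{\omega-1})n^{o(1)}\epsilon_0^{-O(1)}$ time and adds $O(nt\phi^2/\log^3n)$ edges, none shorter than the distance between its ends. Let $P$ be any fixed path with $h$ vertices and length at most $D$. With probability at least $\phi/5$, the augmented graph has a path with the same ends, at least $\phi h/16$ fewer edges, and length at most $\len(P)+2\epsilon_0D$.
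\end{theorem}

Section~\ref{sec:time} bounds the time and size. Section~\ref{sec:partition} analyzes the partition step, using a bound on the linear program that is proved in Sections~\ref{sec:chains} and~\ref{sec:tripod}. Section~\ref{sec:hops} then bounds the hops and the error.

\subsection{Running Time and Hopset Size}\label{sec:time}

Give \textsc{Recurse}$(V,n)$ depth one. The size bound drops by a factor of at least $\ell$ per level, so the depth is at most $J$. Subproblems at the same depth are vertex-disjoint.

A call to \textsc{Partition} makes $\ell^{O(1)}$ searches. Indeed, \textsc{Refine} splits at most $k^2/b$ sets, and searches from the representatives determine $\nu$ and all values of $q$ on $X\times X$. The linear program has $\ell^{O(1)}$ variables. Once $x_1$ is fixed, finding the most violated constraint~\eqref{eq:lines} is a cheapest-path problem with exactly $L$ nodes in an acyclic graph on $X$. The ellipsoid method~\cite{GLS81} therefore solves the program in $\ell^{O(1)}$ time. \textsc{AddEdges} makes $2\sigma$ searches. The leaves of the recursion are disjoint and have at most $t$ vertices each, so Zwick's algorithm costs $\Ot(nt^{\omega-1}/\epsilon_0)$ in total. (Edges longer than $D$ may be deleted at the start.) This proves the time bound.

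Each port accounts for at most $2\sigma(J+1)+t$ new edges. The total is $O(ntJ\sigma/\rho)=O(nt\phi^2/\log^3n)$.

\subsection{Partitioning a Path}\label{sec:partition}

Fix a call to \textsc{Partition}. A path in its graph is \defn{hard} if it has length at most $R/\ell^{50}$ and its bridges have mass less than $\ell^{-24}$. Throughout this subsection, $Q$ is a fixed hard path. The exponent $\alpha<1/2$ in the next lemma is the source of our improvement.

\begin{lemma}\lemmalabelplaceholder
\end{lemma}
\end{document}
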